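\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,hyperref}

\swapnumbers
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Rq}[thm]{Remark}
\newtheorem{Rqs}[thm]{Remarks}

\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\M}{\mathbb M}

\title[A sharp comparison theorem for Neumann eigenvalues]{A sharp comparison theorem for the Neumann eigenvalues of a bounded domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Omega$ be a bounded domain of volume $V$ in a complete manifold $(M^n,g)$ with $\Ric^g\ge (n-1)\kappa$. We prove that the $k$-th non-zero Neumann eigenvalue of $\Omega$ is at most the first non-zero radial Neumann eigenvalue of the ball of volume $V/k$ in the space form of curvature $\kappa$. Equality holds only for $k=1$, on the round sphere and on the real projective space. It follows that the infimum of the admissible constants $A_n$ in the estimate $\lambda_k\le A_na^2+B_n(k/V)^{2/n}$ of Colbois and Maerten is $(n-1)^2/4$. We show that this infimum is not attained when $n=2$. For $\kappa\le0$, the comparison extends to all conformal metrics of the same volume, with $V/k$ replaced by $c_nV/k$. As a corollary, the supremum of the first non-zero eigenvalue over all metrics of unit area on the closed orientable surface of genus $\gamma$ is asymptotic to $\pi\gamma$.
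\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the best upper bounds for the Neumann spectrum of a domain which can be given in terms of its volume and of a lower bound on the Ricci curvature of the ambient manifold.

Our starting point is the following theorem of B.~Colbois and D.~Maerten \cite{CM}. Here and below, eigenvalues are numbered from $\lambda_1=0$.

\begin{thm}[\cite{CM}]\label{cm}
For each $n$ there are constants $A_n,B_n$ with the following property. If $(M^n,g)$ is complete with $\Ric^g\ge-(n-1)a^2$, $a\ge0$, then every smooth bounded domain $\Omega\subset M$ of volume $V$ satisfies
\begin{equation}\label{eqcm}
\lambda_k(\Omega)\le A_na^2+B_n\left(\frac kV\right)^{2/n},\qquad k\in\N^*.
\end{equation}
\end{thm}

\begin{Rqs}\label{history}
\begin{enumerate}
\item For closed manifolds, \eqref{eqcm} goes back to P.~Buser \cite{Bu}, and it is usually quoted with $A_n=(n-1)^2/4$, see \cite[Theorem 1.1]{CM} and \cite{HKP}. As noted in \cite{CM}, the proof for domains does not give this value. For closed manifolds with $\Ric^g\ge0$, P.~Li and S.-T.~Yau \cite[Theorem 17]{LY} give $B_n=n(n+4)\omega_n^{2/n}$, where $\omega_n$ is the volume of the unit ball of $\R^n$ (see also \cite{Fu}).

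\item Building on \cite{CM} and on \cite{Ko,GNY}, A.~Hassannezhad \cite{Ha} proved that \eqref{eqcm} holds, with other dimensional constants, for all metrics on $\Omega$ which are conformal to $g$ and have volume $V$.

\item For Euclidean domains, P.~Kr\"oger \cite{Kr} obtained asymptotically sharp bounds for sums of eigenvalues, and R.~Strichartz \cite{St} extended them to homogeneous spaces. These results depend on the harmonic analysis of the ambient space.
\end{enumerate}
\end{Rqs}

The results in (1) and (2) are proved with test functions of disjoint supports, and this is costly. Let $R$ be the radius of the ball of volume $V/k$ in the model space. On a closed manifold, the covering argument provides $k+1$ disjoint balls of radius only $R/2$, to which one applies Cheng's theorem \cite{Ch}. On a domain, balls have to be replaced by other sets, and the constants $A_n,B_n$ of \cite{CM} grow exponentially with $n$. So we ask the following.

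\medskip
\noindent\textbf{Question:} Is there a sharp comparison theorem behind \eqref{eqcm}, and what is the best constant $A_n$?
\medskip

Throughout, $(M,g)$ is a complete connected Riemannian manifold without boundary, of dimension $n\ge2$. A \emph{bounded domain} is a bounded connected open set $\Omega\subset M$ with Lipschitz boundary, and $\Omega=M$ is allowed when $M$ is compact. The Neumann eigenvalues of the non-negative Laplacian on $\Omega$ are denoted by
$$0=\lambda_1(\Omega)<\lambda_2(\Omega)\le\lambda_3(\Omega)\le\cdots.$$
Let $\M^n_\kappa$ be the simply connected space form of curvature $\kappa\in\R$. We write $\nu_\kappa(w)$ for the smallest non-zero Neumann eigenvalue \emph{with a radial eigenfunction} of the geodesic ball of volume $w$ in $\M^n_\kappa$. If $\kappa>0$ and $w=\Vol(\M^n_\kappa)$, this means $\nu_\kappa(w)=n\kappa$. In the flat case,
$$\nu_0(w)=j_{n/2}^2\left(\frac{\omega_n}{w}\right)^{2/n},$$
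where $j_{n/2}$ is the first positive zero of the Bessel function $J_{n/2}$.

Our main result answers the first half of the question.

\begin{thm}\label{t1}
Let $(M^n,g)$ be complete with $\Ric^g\ge(n-1)\kappa$, $\kappa\in\R$. For every bounded domain $\Omega\subset M$ of volume $V$ and every $k\in\N^*$,
\begin{equation}\label{main}
\lambda_{k+1}(\Omega)\le\nu_\kappa\left(\frac Vk\right).
\end{equation}
Equality holds if and only if $\kappa>0$, $k=1$, and $\Omega=M$ is the sphere or the real projective space of constant curvature $\kappa$.
\end{thm}

For $\kappa=-a^2$, we obtain the following forms of Theorem~\ref{cm}.

\begin{coro}\label{c1}
Suppose that $\Ric^g\ge-(n-1)a^2$, $a\ge0$, and let $\Omega,V,k$ be as above.
\begin{enumerate}
\item[(i)] We have
$$\lambda_{k+1}(\Omega)\le\left(\frac{(n-1)^2}{4}+\frac{j_{n/2}^2}{3}\right)a^2+j_{n/2}^2\left(\frac{\omega_nk}{V}\right)^{2/n}.$$
\item[(ii)] If $L=\log(a^nV/k)\ge1$, then, with $C_n$ depending only on $n$,
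$$\lambda_{k+1}(\Omega)\le\frac{(n-1)^2}{4}\,a^2\left(1+\frac{4\pi^2}{L^2}+\frac{C_n}{L^3}\right).$$
\item[(iii)] For every $A_n>(n-1)^2/4$, there is a $B_n$ for which Theorem~\ref{cm} holds. There is no such $B_n$ if $A_n<(n-1)^2/4$, nor if $n=2$ and $A_2=1/4$, even if one considers only closed hyperbolic manifolds $\Omega=M$.
\end{enumerate}
\end{coro}

\begin{Rqs}
\begin{enumerate}
\item By (iii), Buser's inequality, in the form in which it is quoted in Remark~\ref{history}(1), is false in dimension $2$. We do not know whether the endpoint $A_n=(n-1)^2/4$ is admissible for $n\ge3$, even for closed manifolds. The covering argument recalled above gives a logarithmic remainder as in (ii), with $16\pi^2$ instead of $4\pi^2$.

\item For $a=0$, the constant in (i) is $j_{n/2}^2\omega_n^{2/n}$. It is smaller than that of Li and Yau for $n\ge3$, by a factor which tends to $4$. Its ratio to the Weyl constant $4\pi^2\omega_n^{-2/n}$ tends to $e^2/4$. For $n=2$ it is about $14.68\,\pi$, whereas the equilateral flat torus has $\lambda_2V=8\pi^2/\sqrt3\approx14.51\,\pi$. We do not determine the optimal constant. Note that for flat tori and $k=1$, (i) is exactly Levenshtein's bound \cite{Le,CE} for the density of lattice sphere packings.

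\item For $k=1$ and closed hyperbolic surfaces, the term $4\pi^2/L^2$ was found by M.~Fortier Bourque and B.~Petri \cite{FP} with the Selberg trace formula. Even in that case, \eqref{main} slightly improves their asymptotic bound, see Remark~\ref{fp}.
\end{enumerate}
\end{Rqs}

Our second result is that, up to a constant factor in the volume of the model ball, the comparison holds in the whole conformal class.

\begin{thm}\label{t2}
There is a constant $c_n>0$, depending only on $n$, with the following property. Let $(M^n,g)$ be complete with $\Ric^g\ge-(n-1)a^2$, $a\ge0$, and let $\Omega\subset M$ be a bounded domain of volume $V$. For every metric $\tilde g=e^{2\varphi}g$, $\varphi\in C^\infty(\overline\Omega)$, and every $k\in\N^*$,
$$\lambda_{k+1}(\Omega,\tilde g)\,\Vol(\Omega,\tilde g)^{2/n}\le\nu_{-a^2}\left(\frac{c_nV}{k}\right)V^{2/n}.$$
\end{thm}

In particular, parts (ii) and (iii) of Corollary~\ref{c1} remain true for conformal metrics of volume $V$, so that the infimum of the admissible $A_n$ in Hassannezhad's theorem is also $(n-1)^2/4$.

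This has a consequence for surfaces. Let $\Lambda_k(\gamma)$ be the supremum of the $k$-th non-zero eigenvalue $\lambda_{k+1}$ over all metrics of unit area on the closed orientable surface of genus $\gamma$. The inequality of P.~Yang and S.-T.~Yau \cite{YY} gives $\limsup\Lambda_1(\gamma)/\gamma\le4\pi$. This was lowered to about $3.4\,\pi$ by M.~Karpukhin and D.~Vinokurov \cite{KV}, and to $4(3-\sqrt5)\pi\approx3.056\,\pi$ by A.~Ros \cite{Ro}, which is the best bound known to us. In the other direction, W.~Hide and M.~Magee \cite{HM} showed that this upper limit is at least $\pi$. We close the gap.

\begin{coro}\label{c2}
There is a universal constant $C$ such that, if $L=\log(\gamma/k)\ge1$,
$$\Lambda_k(\gamma)\le\pi(\gamma-1)\left(1+\frac{4\pi^2}{L^2}+\frac C{L^3}\right).$$
Moreover,
$$\lim_{\gamma\to\infty}\frac{\Lambda_1(\gamma)}{\gamma}=\pi,$$
and $\Lambda_k(\gamma)/\gamma$ has the same limit whenever $k=o(\gamma)$.
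\end{coro}

To prove Theorem~\ref{t1}, we give up disjointness. We attach a test function to \emph{every} point of $M$, supported in the ball of the full radius $R$, and we average the variational inequality over the centre. Averaging test functions is Kr\"oger's idea \cite{Kr} (see also \cite{HS}). Our radial profile is, in the flat case, the extremal function of E.~Carlen and M.~Loss \cite{CL} for Nash's inequality, and eigenfunctions of balls play a related role in coding theory \cite{FT}. Maps into the unit sphere of an $L^2$ space built from the distance function are familiar from the work of G.~Besson, G.~Courtois and S.~Gallot \cite{BCG}. The point here is that, for this profile and this normalisation, the Bishop--Gromov inequality gives all the required estimates pointwise and with the constants of the model space. Neither the boundary of $\Omega$ nor the collapsing of $M$ then causes any loss.

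The test functions are constructed in Section~\ref{s2}. Section~\ref{s3} contains the proofs of Theorem~\ref{t1} and Corollary~\ref{c1}, and Section~\ref{s4} those of Theorem~\ref{t2} and Corollary~\ref{c2}.

\section{An averaging approach}\label{s2}

We first work in the model space. Let $s$ be the solution of $s''+\kappa s=0$ with $s(0)=0$, $s'(0)=1$, and put
$$\sigma=n\omega_ns^{n-1},\qquad v_\kappa(r)=\int_0^r\sigma,\qquad b=\frac{\sigma'}{\sigma}=(n-1)\frac{s'}{s}.$$
Since $s'^2+\kappa s^2=1$, we have $b'=-(n-1)/s^2$.

Fix $R>0$, with $R\le\pi/\sqrt\kappa$ if $\kappa>0$, and set $w=v_\kappa(R)$ and $\nu=\nu_\kappa(w)$. Let $u\in C^\infty([0,R])$ be the corresponding radial eigenfunction:
$$u''+bu'+\nu u=0,\qquad u'(0)=u'(R)=0,\qquad u(0)>0.$$
By Sturm's theory, $u$ changes sign exactly once. The function $-\sigma(r)u'(r)=\nu\int_0^ru\sigma$ therefore increases and then decreases, and it vanishes at $0$ and $R$. Hence $u'<0$ on $(0,R)$, and we may normalise $u$ by $u(R)=-1$. Our profile is
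$$f=1+u\ \text{ on }[0,R],\qquad f=0\ \text{ on }[R,\infty).$$
It is $C^1$, non-increasing, and positive on $[0,R)$. From $\int_0^Ru\sigma=0$ and $\int_0^Ru'^2\sigma=\nu\int_0^Ru^2\sigma$, we get
\begin{equation}\label{model}
\int_0^Rf\sigma=w=\beta\int_0^Rf^2\sigma,\qquad \int_0^Rf'^2\sigma=(1-\beta)\,\nu\int_0^Rf^2\sigma,
\end{equation}
where
$$\beta=\frac{w}{w+\int_0^Ru^2\sigma}\in(0,1).$$
The function $h=-f'$ is positive on $(0,R)$, vanishes at both ends, and satisfies
\begin{equation}\label{eqh}
h''+bh'+(b'+\nu)h=0.
\end{equation}

\begin{lem}\label{l1}
The function $-f'/f$ is non-decreasing on $[0,R)$.
\end{lem}

\begin{proof}
We first check that $f/s^2$ is non-increasing on $(0,R)$. This is clear if $\kappa\le0$. Otherwise we rescale so that $\kappa=1$ and $s=\sin$. By \eqref{eqh}, the function $G=\sigma(h's-hs')$ satisfies $G'=(n-\nu)\sigma hs$, so it is monotone. As $G(0)=0$ and $G(R)=\sigma(R)s(R)h'(R)\le0$, we have $G\le0$, that is, $h/s$ is non-increasing. It follows that
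$$f(r)=\int_r^Rh\le\frac{h(r)}{\sin r}\int_r^\pi\sin t\,dt=h(r)\,\frac{\sin r}{1-\cos r},$$
and so
$$\Big(\log\frac f{s^2}\Big)'=-\frac hf-\frac{2\cos r}{\sin r}\le-\frac{1+\cos r}{\sin r}\le0.$$

For any $\kappa$, consider now $W=\sigma(f'^2-ff'')=\sigma f^2\,(-f'/f)'$. Using $f''+bf'=\nu(1-f)$ and \eqref{eqh}, we find
$$W'=\sigma f'(\nu+b'f)=\sigma h\left((n-1)\frac f{s^2}-\nu\right).$$
The last factor is non-increasing, so $W'$ can change sign only from positive to negative. Since $W(0)=W(R)=0$, we conclude that $W\ge0$.
\end{proof}

We now transplant $f$ to a complete manifold $(M^n,g)$ with $\Ric^g\ge(n-1)\kappa$. We write $dx$ or $dy$ for the Riemannian measure, and $|E|$ for the volume of a set $E$. The Bishop--Gromov theorem (see \cite{Sa}) will be used in the following form: for each $y\in M$, there is a non-increasing function $\theta_y$ with values in $[0,1]$ such that
\begin{equation}\label{bg}
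\int_M\chi(d(x,y))\,dx=\int\chi(r)\,\theta_y(r)\,\sigma(r)\,dr
\end{equation}
for all bounded Borel functions $\chi$ with bounded support. Here $r$ ranges over $(0,\infty)$, or over $(0,\pi/\sqrt\kappa)$ if $\kappa>0$. For $x,y\in M$, define
$$f_x(y)=f(d(x,y)),\qquad q(y)=\int_Mf_x(y)^2\,dx,\qquad\psi_x(y)=\frac{f_x(y)}{\sqrt{q(y)}}.$$
The function $q$ is positive and locally Lipschitz. Thus each $\psi_x$ is Lipschitz, and it vanishes outside $B(x,R)$. By \eqref{bg} and \eqref{model},
\begin{equation}\label{mass}
\int_Mf_x(y)\,dy\le w\qquad\text{for all }x\in M.
\end{equation}

\begin{lem}\label{l2}
The family $(\psi_x)_{x\in M}$ has the following properties.
\begin{enumerate}
\item[(i)] For all $y\in M$, $\ \displaystyle\int_M\psi_x(y)^2\,dx=1$.
\item[(ii)] For all $y\in M$, $\ \displaystyle\int_M|\nabla\psi_x(y)|^2\,dx\le(1-\beta)\,\nu$.
\item[(iii)] For every finite Borel measure $\mu$ on $M$ with bounded support, and every $\phi\in L^2(\mu)$,
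$$\int_M\left(\int\psi_x\phi\,d\mu\right)^2dx\le\beta\left(\sup_{x\in M}\int f_x\,d\mu\right)\int\phi^2\,d\mu.$$
\end{enumerate}
\end{lem}

\begin{proof}
Property (i) is the definition of $q$. For the other two, suppose that a function $\chi$ on $[0,R]$ satisfies $\int_0^R\chi\sigma=0$, and that $\chi\le0$ on $[0,r_0)$ and $\chi\ge0$ on $(r_0,R]$ for some $r_0\in(0,R)$. As $\theta_y$ is non-increasing,
$$\int_0^R\chi\,\theta_y\,\sigma=\int_0^R\chi\,\big(\theta_y-\theta_y(r_0)\big)\,\sigma\le0.$$
By \eqref{model}, this applies to $\chi=f(1-\beta f)$, because $f$ decreases. It also applies to $\chi=f'^2-(1-\beta)\nu f^2$, by Lemma~\ref{l1}. Therefore
\begin{equation}\label{ratios}
\int_Mf_x(y)\,dx\le\beta\,q(y),\qquad\int_Mf'(d(x,y))^2\,dx\le(1-\beta)\,\nu\,q(y).
\end{equation}

Fix $y$. For almost every $x$, namely for $x\ne y$ outside the cut locus of $y$, the function $f_x$ is differentiable at $y$, and $|\nabla f_x(y)|=|f'(d(x,y))|$. By dominated convergence, $q$ is differentiable at $y$, with $\nabla q=2\int_Mf_x\nabla f_x\,dx$. Expanding the square, we get at the point $y$
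$$\int_M|\nabla\psi_x|^2dx=\frac1q\int_M\Big|\nabla f_x-\frac{f_x\nabla q}{2q}\Big|^2dx=\frac1q\int_M|\nabla f_x|^2dx-\frac{|\nabla q|^2}{4q^2}.$$
So (ii) follows from the second inequality in \eqref{ratios}.

Finally, the Cauchy--Schwarz inequality gives
\begin{equation}\label{cs}
\left(\int\psi_x\phi\,d\mu\right)^2\le\left(\int f_x\,d\mu\right)\left(\int f_x\,\frac{\phi^2}{q}\,d\mu\right).
\end{equation}
We bound the first factor by its supremum and integrate in $x$. By Fubini's theorem and the first inequality in \eqref{ratios}, the integral of the second factor is at most $\beta\int\phi^2d\mu$. This proves (iii).
\end{proof}

\section{Proof of Theorem~\ref{t1} and of Corollary~\ref{c1}}\label{s3}

\begin{proof}[Proof of Theorem~\ref{t1}]
We apply Section~\ref{s2} with $w=V/k$. This is possible also for $\kappa>0$, since then $V\le\Vol(\M^n_\kappa)$. Let $(\phi_i)_{i\ge1}$ be an orthonormal basis of $L^2(\Omega)$ made of Neumann eigenfunctions, with eigenvalues $\lambda_i=\lambda_i(\Omega)$. The restriction of $\psi_x$ to $\Omega$ lies in $H^1(\Omega)$, and its expansion in this basis gives
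\begin{equation}\label{var}
\lambda_{k+1}\int_\Omega\psi_x^2-\int_\Omega|\nabla\psi_x|^2\le\sum_{i=1}^k(\lambda_{k+1}-\lambda_i)\left(\int_\Omega\psi_x\phi_i\right)^2.
\end{equation}
We integrate over $x\in M$ and use Lemma~\ref{l2}, where $\mu$ is the Riemannian measure restricted to $\Omega$. In view of \eqref{mass}, we obtain
$$V\big(\lambda_{k+1}-(1-\beta)\nu\big)\le\beta w\sum_{i=1}^k(\lambda_{k+1}-\lambda_i).$$
Since $w=V/k$, this reads
\begin{equation}\label{strong}
\lambda_{k+1}+\frac{\beta}{1-\beta}\cdot\frac1k\sum_{i=1}^k\lambda_i\le\nu,
\end{equation}
and \eqref{main} is proved.

Suppose now that $\lambda_{k+1}=\nu$. As $\lambda_2>0$, \eqref{strong} forces $k=1$, so that $w=V$. Moreover, there is no loss when the first factor in \eqref{cs} is replaced by $w$, for the constant function $\phi=\phi_1$. The second factor is positive as soon as $d(x,\Omega)<R$. Hence, by continuity and \eqref{mass},
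$$\int_\Omega f_x=\int_Mf_x=w\qquad\text{for all }x\in\overline\Omega.$$
The first equality shows that $B(x,R)\subset\overline\Omega$ for all $x\in\overline\Omega$. Thus $\overline\Omega=M$, and $\Omega=M$ because the boundary is Lipschitz. The second equality shows that $\theta_x=1$ on $(0,R)$, so that $|B(x,R)|=v_\kappa(R)=|M|$ for all $x$. Therefore $M$ has diameter at most $R$ and, by the equality case of Bishop's inequality, constant curvature $\kappa$.

Write $M=\M^n_\kappa/\Gamma$, and let $D$ be the closed Dirichlet fundamental domain of $\Gamma$ centred at a point $o$. It is contained in the closed ball $\overline B(o,R)$ and has the same volume, so $D=\overline B(o,R)$. If $\Gamma$ is trivial, then $M$, being compact, is a sphere. If not, $D$ is a locally finite intersection of half-spaces, so the sphere $\partial B(o,R)$ contains an open piece of a totally geodesic hypersurface. This happens only when $\kappa>0$ and $D$ is a hemisphere. Then $\Gamma$ has order $2$ and acts freely, so $M$ is the real projective space.

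Conversely, let $\kappa=1$. The sphere has $\lambda_2=n=\nu_1(V)$. The projective space has $\lambda_2=2(n+1)$, and this is also the eigenvalue of the radial Neumann eigenfunction $\cos^2r-\frac1{n+1}$ of the hemisphere, which changes sign once.
\end{proof}

To deduce Corollary~\ref{c1}, we need to estimate $\nu_{-a^2}(w)=a^2\nu_{-1}(a^nw)$. From now on, we put $\rho=(n-1)/2$.

\begin{lem}\label{l3}
The function $\nu_{-1}$ is non-increasing, and for $w=v_{-1}(R)$,
$$\frac{\pi^2}{R^2}\le\nu_{-1}(w)-\rho^2\le\min\left\{\frac{j_{n/2}^2}{R^2},\ \frac{\pi^2}{R^2}+\frac{(n^2-1)\pi^4}{12R^3}\right\}.$$
\end{lem}

\begin{proof}
By \eqref{eqh}, the function $z=\sqrt\sigma\,h\in H^1_0(0,R)$ solves
$$-z''+Uz=(\nu-\rho^2)z,\qquad U(r)=\frac{n^2-1}{4\sinh^2r}.$$
It is positive, so it is the ground state, and
$$\nu-\rho^2=\min_{\zeta\in H^1_0(0,R)\setminus\{0\}}\frac{\int_0^R(\zeta'^2+U\zeta^2)}{\int_0^R\zeta^2}.$$
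This gives the monotonicity and, as $U\ge0$, the lower bound. For the first upper bound, use $U\le(n^2-1)/(4r^2)$ and take $\zeta=\sqrt r\,J_{n/2}(j_{n/2}r/R)$. For the second one, take $\zeta=\sin(\pi r/R)$, and use $\zeta\le\pi r/R$ together with $\int_0^\infty r^2\sinh^{-2}r\,dr=\pi^2/6$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c1}]
For $a=0$, (i) is Theorem~\ref{t1}. For $a>0$, we rescale so that $a=1$, and we write $w=V/k=v_{-1}(R)$.

We have $w\le\omega_n\sinh^nR$ and $R^{-2}\le\frac13+\sinh^{-2}R$. Lemma~\ref{l3} therefore gives
\begin{equation}\label{explicit}
\nu_{-1}(w)\le\rho^2+\tfrac13j_{n/2}^2+\nu_0(w),
\end{equation}
which proves (i). For $w\ge1$ we have $R=\frac{\log w}{n-1}+O(1)$, so (ii) also follows from Lemma~\ref{l3}.

Let $A>\rho^2$ and $R_0=j_{n/2}/\sqrt{A-\rho^2}$. If $R\ge R_0$, then $\nu_{-1}(w)\le A$. If $R<R_0$, then $w\le\omega_nR^ne^{nR_0}$, so that $j_{n/2}^2/R^2\le e^{2R_0}\nu_0(w)$. In both cases $\nu_{-1}(w)\le A+e^{2R_0}\nu_0(w)$, and the first assertion of (iii) follows.

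For the second assertion, take a closed hyperbolic manifold $\M^n_{-1}/\Gamma$. These exist in every dimension \cite{Bo}. Since $\Gamma$ is residually finite, it has a decreasing sequence of normal subgroups $\Gamma_i$ of finite index with trivial intersection. Let $M_i=\M^n_{-1}/\Gamma_i$, let $V_i\to\infty$ be its volume, and let $N_i(\lambda)$ be the number of its eigenvalues in $[0,\lambda]$. We use the limit formula of D.~DeGeorge and N.~Wallach \cite{DW},
\begin{equation}\label{dw}
N_i(\lambda)/V_i\longrightarrow\mathcal N(\lambda)\qquad\text{for all }\lambda\ge0.
\end{equation}
Here $\mathcal N$ is the spectral function of hyperbolic space, defined from its heat kernel by $p_t(o,o)=\int e^{-t\lambda}d\mathcal N(\lambda)$. It is continuous, it vanishes on $[0,\rho^2]$, and for $n=2$,
$$\mathcal N\Big(\frac14+\tau^2\Big)=\frac1{2\pi}\int_0^\tau t\tanh(\pi t)\,dt\le\frac{\tau^3}{6}.$$
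(To see \eqref{dw}, note that the heat trace of $M_i$ divided by $V_i$ is the mean of $\sum_{\gamma\in\Gamma_i}p_t(x,\gamma x)$ over a fundamental domain of $\Gamma$. It tends to $p_t(o,o)$ by dominated convergence, and the continuity theorem for Laplace transforms applies.)

Assume that \eqref{eqcm} holds on all the $M_i$, and take $k=N_i(\lambda)+1$, so that $\lambda_k(M_i)>\lambda$. Letting $i\to\infty$, we get
$$\lambda\le A_n+B_n\,\mathcal N(\lambda)^{2/n}\qquad\text{for all }\lambda\ge0.$$
The choice $\lambda=\rho^2$ gives $A_n\ge\rho^2$. If $n=2$ and $A_2=1/4$, we get $\tau^2\le B_2\tau^3/6$ for all $\tau>0$, which is impossible.
\end{proof}

\begin{Rq}\label{fp}
For a closed hyperbolic surface of genus $\gamma$ and $k=1$, we have $\cosh R=2\gamma-1$. Write $\nu=\frac14+\tau^2$. By Lemma~\ref{l3}, $\tau R\to\pi$ as $\gamma\to\infty$. The function $u$ is a multiple of the Legendre function
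$$P_{-\frac12+i\tau}(\cosh r)=2\operatorname{Re}\left[\frac{\Gamma(i\tau)\,e^{(i\tau-\frac12)r}}{\sqrt\pi\,\Gamma(\frac12+i\tau)}\;{}_2F_1\big(\tfrac12,\tfrac12-i\tau;1-i\tau;e^{-2r}\big)\right].$$
The quotient of Gamma functions has argument $-\frac\pi2+2\tau\log2+O(\tau^3)$, and $\frac12-i\tau$ has argument $-2\tau+O(\tau^3)$. The condition $u'(R)=0$ thus becomes $\tau(R+2\log2-2)=\pi+O(\tau^3)$, whence $\pi/\tau=\log\gamma+4\log2-2+o(1)$. For large $\gamma$, Theorem~\ref{t1} gives
$$\lambda_2\le\frac14+\left(\frac{\pi}{\log\gamma+0.7725}\right)^2.$$
The bound of \cite{FP} has $0.7436$ in place of $0.7725$.
\end{Rq}

\section{Proof of Theorem~\ref{t2} and of Corollary~\ref{c2}}\label{s4}

By \eqref{explicit} and scaling, $\limsup_{a\to0}\nu_{-a^2}(w)\le\nu_0(w)$, so it suffices to treat $a>0$. After rescaling $g$ and then $\tilde g$, we may assume that
$$a=1,\qquad\Vol(\Omega,\tilde g)=V.$$
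Distances, gradients and volumes $|E|$ always refer to $g$. We set $\lambda=\lambda_{k+1}(\Omega,\tilde g)$ and $d\mu=\mathbf 1_\Omega\,e^{n\varphi}dy$. The Dirichlet energy of $\tilde g$ is
$$\mathcal E(\psi)=\int_\Omega|\nabla\psi|^2e^{(n-2)\varphi}\,dy.$$
The letters $c$ and $C$, with or without an index, denote positive constants which depend only on $n$.

The argument of Section~\ref{s3} still works if $\mu$ is dominated, at unit scale, by a multiple of the Riemannian measure. We shall see that either this holds outside a set of $\mu$-measure $O(k)$, or $\lambda\le\rho^2$.

Choose a maximal family of points $z_i\in M$ at mutual distances at least $1$. Assign each point of $M$ to the nearest $z_i$, taking the smallest index in case of a tie. This partitions $M$ into Borel \emph{cells} $Q_i$ with
$$B(z_i,1/2)\subset Q_i\subset B(z_i,1).$$
Only finitely many cells meet $\Omega$. By the Bishop--Gromov inequality, $|B(z_i,6)|\le C|Q_i|$, and each $z_i$ is within distance $5$ of at most $C$ other centres.

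We need the following result of A.~Grigor'yan, Y.~Netrusov and S.-T.~Yau. An \emph{annulus} in a metric space $X$ is a set $A=\{y\in X:r\le d(x,y)<r'\}$ with $x\in X$ and $0\le r<r'<\infty$, and $2A=\{y\in X:r/2\le d(x,y)<2r'\}$.

\begin{thm}[{\cite[Theorem 1.1]{GNY}}]\label{gny}
Let $X$ be a compact metric space in which every ball can be covered by $N$ balls of half the radius, and let $m$ be a finite non-atomic Borel measure on $X$ with $m(X)>0$. For every $\ell\in\N^*$, there are annuli $A_1,\dots,A_\ell$ such that the sets $2A_j$ are disjoint and $m(A_j)\ge c(N)\,m(X)/\ell$, where $c(N)>0$ depends only on $N$.
\end{thm}

The next lemma is a localised version of Hassannezhad's estimate \cite{Ha}, which is the case $S=\Omega$.

\begin{lem}\label{l4}
Let $S\subset M$ be a Borel set with $\mu(S)>0$, and let $S^*=\{y\in M:d(y,S)<3\}$. Then
$$\lambda\le C\,\frac{\big(k+|S^*\cap\Omega|\big)^{2/n}\,\mu(S^*)^{1-2/n}}{\mu(S)}.$$
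\end{lem}

\begin{proof}
Put $m_i=\mu(S\cap Q_i)$. The centres can be coloured with at most $C$ colours, in such a way that centres of the same colour are at distance greater than $5$. Hence there is a finite set $I$ of indices of the same colour, with $m_i>0$ for $i\in I$, such that $\sum_{i\in I}m_i\ge c\,\mu(S)$. For $i\in I$, the closed balls $X_i=\overline B(z_i,2)$ are disjoint and contained in $S^*$. By the Bishop--Gromov inequality, each $X_i$ with the induced distance has the covering property of Theorem~\ref{gny} with $N\le C$. Also $|X_i|\le C$, and $|B(x,t)\cap X_i|\le Ct^n$ for all $x$ and all $t>0$. Set
$$\chi_i=\min\big\{1,(2-d(z_i,\cdot))_+\big\},\qquad K=3(k+1),\qquad\alpha=\frac1{2K+1}\sum_{i\in I}m_i.$$
We construct Lipschitz functions of two kinds.

\begin{itemize}
\item Let $i\in I$ with $m_i\ge\alpha$. We apply Theorem~\ref{gny} to $X_i$ and to the restriction of $\mu$ to $S\cap Q_i$, with $\ell=\lfloor m_i/\alpha\rfloor\ge m_i/(2\alpha)$. Consider one of the resulting annuli $A$, with centre $x$ and radii $r<r'$. Let $\eta$ be equal to $1$ on $[r,r']$ and to $0$ outside $[r/2,2r']$, continuous, and affine on the remaining intervals (there is no inner interval if $r=0$). The function $\psi=\chi_i\,\eta(d(x,\cdot))$ vanishes outside $2A\subset X_i$ and equals $1$ on $A\cap Q_i$. Thus $\int\psi^2d\mu\ge c\alpha$, and the volume bounds above give $\int_M|\nabla\psi|^n\le C$.

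\item We gather the indices $i\in I$ with $m_i<\alpha$ into disjoint groups $J$ with $\alpha\le\sum_{i\in J}m_i<2\alpha$, leaving out a total mass smaller than $\alpha$. For each group, the function $\psi=\sum_{i\in J}\chi_i$ satisfies $\int\psi^2d\mu\ge\alpha$ and $\int_\Omega|\nabla\psi|^n\le|\Omega\cap\{\psi\ne0\}|$.
\end{itemize}

Altogether there are at least $(\sum_{i\in I}m_i-\alpha)/(2\alpha)=K$ functions, and we keep $K$ of them. The sets $\{\psi\ne0\}$ are disjoint subsets of $S^*$. So the numbers $\int_\Omega|\nabla\psi|^n$ have sum at most $CK+|S^*\cap\Omega|$, and the numbers $\mu(\{\psi\neq0\})$ have sum at most $\mu(S^*)$. Consequently, at least $K/3=k+1$ of the functions satisfy both
$$\int_\Omega|\nabla\psi|^n\le\frac{3(CK+|S^*\cap\Omega|)}{K}\qquad\text{and}\qquad\mu(\{\psi\ne0\})\le\frac{3\mu(S^*)}{K}.$$
They are orthogonal in $L^2(\mu)$ and for $\mathcal E$. By H\"older's inequality,
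$$\mathcal E(\psi)\le\left(\int_\Omega|\nabla\psi|^n\right)^{2/n}\mu(\{\psi\ne0\})^{1-2/n},$$
while $\int\psi^2d\mu\ge c\,\mu(S)/K$. The min-max principle gives the lemma.
\end{proof}

\begin{coro}\label{c3}
There is a constant $T>0$, depending only on $n$, with the following property. Let $S$ be the union of the cells with $\mu(Q_i)>T|Q_i|$. Then $\mu(S)\le Tk$ or $\lambda\le\rho^2$.
\end{coro}

\begin{proof}
Let $T>0$ be arbitrary for the moment. The constants below do not depend on it. Suppose that $\mu(S)>Tk$, and let $S'$ be the union of the cells which meet $S^*$. It is covered by the balls $B(z_i,6)$ with $Q_i\subset S$, so
$$|S'|\le C|S|\le C\mu(S)/T.$$
The cells outside $S$ satisfy $\mu(Q_i)\le T|Q_i|$, whence $\mu(S')\le\mu(S)+T|S'|\le C\mu(S)$. As $S^*\subset S'$ and $k<\mu(S)/T$, Lemma~\ref{l4} yields $\lambda\le CT^{-2/n}$. This is at most $\rho^2$ for a suitable $T=T(n)$.
\end{proof}

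\begin{proof}[Proof of Theorem~\ref{t2}]
We have to prove that $\lambda\le\nu_{-1}(c_nV/k)$. Since $\nu_{-1}>\rho^2$, we may assume that $\lambda>\rho^2$. Then the set $S$ of Corollary~\ref{c3} satisfies $\mu(S)\le Tk$. Let $\mu'$ be the restriction of $\mu$ to $M\setminus S$, so that $\mu'(Q_i)\le T|Q_i|$ for every cell.

We apply Section~\ref{s2} with $\kappa=-1$ and with a radius $R\ge1$, to be chosen later. We first observe that
\begin{equation}\label{top}
f(0)\le Cw,\qquad\beta w\ge c.
\end{equation}
Indeed, $\sigma(r)h(r)=\nu\int_0^ru\sigma\le\nu f(0)\,r\sigma(r)$, so $f(r)\ge f(0)(1-\nu r^2/2)$ on $[0,R]$. By Lemma~\ref{l3}, $\nu\le\rho^2+j_{n/2}^2$. Hence $f\ge f(0)/2$ on an interval $[0,c]$, and $w=\int_0^Rf\sigma\ge cf(0)$. Then \eqref{model} gives $w\le\beta f(0)w\le C\beta w^2$, which proves \eqref{top}.

The cells have diameter at most $2$, and $f$ is non-increasing. Hence, by \eqref{bg}, for every $x\in M$,
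\begin{align*}
\int f_x\,d\mu'\le T\sum_i|Q_i|\sup_{Q_i}f_x&\le T\int_0^\infty f\big((r-2)_+\big)\,\sigma(r)\,dr\\
&\le Tf(0)\,v_{-1}(3)+T\int_1^Rf(r)\,\sigma(r+2)\,dr.
\end{align*}
Since $\sigma(r+2)\le C\sigma(r)$ for $r\ge1$, it follows from \eqref{top} that
\begin{equation}\label{light}
\sup_{x\in M}\int f_x\,d\mu'\le Cw.
\end{equation}

Let $P$ be the orthogonal projection of $L^2(\mu)$ onto the span of the first $k$ Neumann eigenfunctions $\phi_1,\dots,\phi_k$ of $\tilde g$. Let $P'$ be the orthogonal projection onto the span of the functions $\mathbf 1_{M\setminus S}\,\phi_i$, $1\le i\le k$. The range of $P$ lies in the orthogonal sum of $L^2(S,\mu)$ and the range of $P'$. Therefore, with norms taken in $L^2(\mu)$,
$$\|P\psi_x\|^2\le\int_S\psi_x^2\,d\mu+\|P'\psi_x\|^2.$$
We integrate in $x$. For the first term we use Lemma~\ref{l2}(i). For the second, we apply Lemma~\ref{l2}(iii), with the measure $\mu'$, to each element of an orthonormal basis of the range of $P'$. By \eqref{light} and \eqref{top},
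\begin{equation}\label{proj}
\int_M\|P\psi_x\|^2\,dx\le\mu(S)+Ck\beta w\le C_1k\beta w,
\end{equation}
where $C_1$ does not depend on $R\ge1$. On the other hand, Lemma~\ref{l2} and H\"older's inequality give
$$\int_M\|\psi_x\|^2dx=V,\qquad\int_M\mathcal E(\psi_x)\,dx\le(1-\beta)\nu\int_\Omega e^{(n-2)\varphi}dy\le(1-\beta)\,\nu V.$$
Integrating the inequality $\lambda\big(\|\psi_x\|^2-\|P\psi_x\|^2\big)\le\mathcal E(\psi_x)$ and using \eqref{proj}, we arrive at
\begin{equation}\label{final}
\lambda\,(V-C_1k\beta w)\le(1-\beta)\,\nu_{-1}(w)\,V\qquad\text{for all }w\ge v_{-1}(1).
\end{equation}
There are two cases.
\begin{itemize}
\item[1)] If $V/k\ge C_1v_{-1}(1)$, we take $w=V/(C_1k)$ in \eqref{final} and obtain $\lambda\le\nu_{-1}(V/(C_1k))$. Since $\nu_{-1}$ is non-increasing, any $c_n\le1/C_1$ is suitable.

\item[2)] If $V/k<C_1v_{-1}(1)$, Lemma~\ref{l4} with $S=\Omega$ gives $\lambda\le C_2(k/V)^{2/n}$. By Lemma~\ref{l3} and the inequality $v_{-1}(r)\ge\omega_nr^n$,
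$$\nu_{-1}\left(\frac{c_nV}{k}\right)\ge\pi^2\left(\frac{\omega_nk}{c_nV}\right)^{2/n}.$$
So any $c_n\le\omega_n(\pi^2/C_2)^{n/2}$ is suitable.
\end{itemize}
The smaller of these two values of $c_n$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c2}]
Every metric on a closed orientable surface of genus $\gamma\ge2$ is conformal to a hyperbolic metric, whose area is $4\pi(\gamma-1)$. Theorem~\ref{t2} gives
$$\Lambda_k(\gamma)\le4\pi(\gamma-1)\;\nu_{-1}\left(\frac{4\pi c_2(\gamma-1)}{k}\right).$$
For $L\ge1$, the radius of the corresponding ball is $R=L+O(1)$, and it is bounded away from $0$. The upper bound now follows from Lemma~\ref{l3}. In particular, $\limsup\Lambda_k(\gamma)/\gamma\le\pi$ if $k=o(\gamma)$.

Conversely, for every $\varepsilon>0$ and every sufficiently large $\gamma$, there is a closed hyperbolic surface of genus $\gamma$ whose first non-zero eigenvalue is at least $\frac14-\varepsilon$. Hide and Magee \cite{HM} proved this along a sequence of genera, and N.~Anantharaman and L.~Monk \cite{AM} showed that the Weil--Petersson probability of this event tends to $1$ as $\gamma\to\infty$. Hence $\Lambda_k(\gamma)\ge\Lambda_1(\gamma)\ge(1-4\varepsilon)\pi(\gamma-1)$ for large $\gamma$.
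\end{proof}

\begin{Rq}
Orientability plays no role in the upper bound. On a closed surface of Euler characteristic $\chi$, every metric of unit area satisfies $\lambda_{k+1}\le(\frac\pi2+o(1))|\chi|$ as $|\chi|/k\to\infty$. We do not know whether Theorem~\ref{t2} holds with $c_n=1$.
\end{Rq}

\end{document}
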